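\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ua}{\mathbf{a}}
\newcommand{\ub}{\mathbf{b}}
\newcommand{\ud}{\mathbf{d}}
\newcommand{\ue}{\mathbf{e}}
\newcommand{\uf}{\mathbf{f}}
\newcommand{\ug}{\mathbf{g}}
\newcommand{\uL}{\mathbf{L}}
\newcommand{\up}{\mathbf{p}}
\newcommand{\uP}{\mathbf{P}}
\newcommand{\uq}{\mathbf{q}}
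\newcommand{\uu}{\mathbf{u}}
\newcommand{\uv}{\mathbf{v}}
\newcommand{\uw}{\mathbf{w}}
\newcommand{\ux}{\mathbf{x}}
\newcommand{\uy}{\mathbf{y}}
\newcommand{\uz}{\mathbf{z}}
\newcommand{\uxi}{{\boldsymbol{\xi}}}
\newcommand{\et}{\quad\text{and}\quad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\Log}{Log}

\begin{document}

\title[Universality in multi-parametric geometry of numbers]
{Universality in\\ multi-parametric geometry of numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, in each dimension $n\ge 3$, the asymptotic values of the
multi-parametric successive minima encode the growth of integral points on
an arbitrary affine variety. It follows that no algorithm decides which
linear constraints hold between these values. We also give negative answers
to both questions of Roy on integral $2$-parameter $3$-systems.
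\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $n\ge 2$ and let $A\in\GL_n(\bR)$ have rows $A_1,\dots,A_n$. For
$\uq\in\bR^n$ and $1\le j\le n$, write $L_{A,j}(\uq)$ for the least real
number $t$ such that the inequalities
\[
 |A_i\ux|\le \exp(t-q_i)\quad(1\le i\le n)
\]
have $j$ linearly independent solutions $\ux\in\bZ^n$, and put
$\uL_A=(L_{A,1},\dots,L_{A,n})$. The basic example is the matrix $A_\uxi$ of
the forms $x_0$, $x_0\xi_1-x_1,\dots,x_0\xi_{n-1}-x_{n-1}$, which governs
weighted and multiplicative approximation to the point
$\uxi=(1,\xi_1,\dots,\xi_{n-1})$.

On the ray of parameters attached to unweighted approximation, these maps
are completely understood. Schmidt and Summerer \cite{SS2009,SS2013} showed
that they stay at bounded distance from piecewise linear maps obeying simple
local rules, and Roy \cite{R2015} proved that all such piecewise linear maps
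occur. This turns questions on exponents of approximation into
combinatorics. It leads, for instance, to the fact that their spectra are
semi-algebraic for $n=3$ \cite{R2017}. Other rays are treated in
\cite{DFSU,So}. For several parameters, German \cite{G2022} obtained
constraints on $\uL_A$, without a converse.

In \cite{R2026}, Roy computes $\uL_A$ on an angular sector for certain points
$(1,\xi,\xi^2)$. He singles out, as the main open problem of the subject,
whether conditions of the above kind characterize the maps $\uL_A$ for
$n\ge3$ up to bounded error, or at least up to $o(\|\uq\|)$. For $n=3$ he
proposes a class of model maps, the integral $2$-parameter $3$-systems. He
asks whether each $\uL_A$ is at bounded distance from such a system, and
whether each such system is at bounded distance from some $\uL_A$.

We show that both answers are negative. The first property fails for almost
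every $A$, and the second fails even with an error $o(\|\uq\|)$
(Theorem~\ref{thm:questions}). Our main result explains the second failure,
and shows what any characterization would have to contain. For each $n\ge3$,
the possible limits of $\uL_A(T\uq)/T$ at finitely many points $\uq$ encode
the growth rates of the solutions of \emph{any} system of Diophantine
equations (Theorem~\ref{thm:main}). This already happens for approximation
to a pair of real numbers. Hence these sets of limits need not be
semi-algebraic, it is undecidable whether one linear inequality between the
minima follows from others, and Hall's conjecture on $|x^3-y^2|$ is one such
implication (Corollary~\ref{cor:main}). Moreover, recognizing which
explicitly given systems come from real matrices is at least as hard as
Hilbert's tenth problem over $\bQ$ (Theorem~\ref{thm:H10}). The precise
statements are in section~\ref{sec:main}. We leave open whether each $\uL_A$
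is within $o(\|\uq\|)$ of a system.

The proof rests on the fact that, with two parameters, one continued
fraction can be seen in three distant regions of the parameter space. Each
region also displays the digits of an expansion of Ostrowski type relative
to that continued fraction. We use two regions to force the partial
quotients to be equal. In the third, the digits then multiply like the
coefficients of a power series, and we impose equations on them.

Several ingredients are borrowed. Equations are encoded by incidences
following von Staudt, as in the universality theorems of Mn\"ev \cite{Mn} and
Sturmfels \cite{St}. The link between short vectors and linear recurrences
among digits is familiar from number walls \cite{ANL}. The use of Pell's
equation in section~\ref{sec:appl} is due to Denef \cite{De}.

\section{Basic tools and preliminary observations}
\label{sec:tool}

We use the maximum norm on $\bR^n$. We write $\ue_1,\dots,\ue_n$ for the
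standard basis, and $\Phi$ for the map that sorts coordinates in
non-decreasing order.

\subsection{Two rings with a degree}
The triple $(K,R,\deg)$ always denotes one of the following.
\begin{itemize}
\item[(P)] $R=\bF[t]$ and $K=\bF((1/t))$ for a field $\bF$ of characteristic
zero, and $\deg$ is a positive multiple of the usual degree.
\item[(Z)] Fix positive numbers $T_\nu\to\infty$ and a non-principal
ultrafilter $\cU$. For a real sequence $x=(x_\nu)$, put
$\deg x=\lim_\cU T_\nu^{-1}\log|x_\nu|$. Then $K$ is the ring of sequences
with $\deg x<\infty$ modulo those with $\deg x=-\infty$ (Robinson's
asymptotic field \cite{LR}). The subring $R$ consists of the classes of
sequences $(a_\nu/d_\nu)$ with $a_\nu,d_\nu\in\bZ$, $d_\nu\ge1$ and
$\deg(d_\nu)=0$.
\end{itemize}
In both cases $K$ is a field, $-\deg$ is a valuation, and each $x\in K$
satisfies $\deg(x-a)\le0$ for some $a\in R$. The ring $R$ is a B\'ezout
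domain (in case (Z), take greatest common divisors term by term). Its units
are its elements of degree $0$, and together with $0$ they form a field $k$.
We constantly use that \emph{an element of $R$ of negative degree is zero}.

\subsection{Lattices}
A \emph{lattice} is a module $\Lambda=AR^n$ with $A\in\GL_n(K)$. We put
$d(\Lambda)=\deg\det A$, we denote the dual lattice by $\Lambda^*$, and we
write $\Lambda_\uxi=A_\uxi R^n$. For $\ux\in K^n$ and $\uq\in\bR^n$, let
\[
 L_\ux(\uq)=\max_i\,(q_i+\deg x_i).
\]
Let $L_{\Lambda,j}(\uq)$ be the infimum of the numbers $c$ for which $\Lambda$
has $j$ linearly independent points with $L_\ux(\uq)\le c$, and let
$\uL_\Lambda=(L_{\Lambda,1},\dots,L_{\Lambda,n})$.

Linearly independent points $\ub_1,\dots,\ub_n$ of $\Lambda$ form a
\emph{reduced basis at $\uq$} if
\[
 L_{\ub_1}(\uq)+\dots+L_{\ub_n}(\uq)\le d(\Lambda)+q_1+\dots+q_n.
\]
Expanding their determinant shows that equality then holds and that they
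are a basis of $\Lambda$. By Cramer's rule,
\begin{equation}
\label{eq:reduced}
 L_{a_1\ub_1+\dots+a_n\ub_n}(\uq)=\max_j\big(\deg a_j+L_{\ub_j}(\uq)\big)
 \quad(a_1,\dots,a_n\in K).
\end{equation}
So $\uL_\Lambda(\uq)=\Phi(L_{\ub_1}(\uq),\dots,L_{\ub_n}(\uq))$. The dual basis
is reduced at $-\uq$, with the opposite values. Thus
\begin{equation}
\label{eq:dual}
 L_{\Lambda^*,1}(-\uq)=-L_{\Lambda,n}(\uq).
\end{equation}
In case (P), the next lemma goes back to Mahler \cite{Mah}; see also
\cite{RW}.

\begin{lemma}
\label{lem:reduced}
Each lattice $\Lambda=AR^n$ has a reduced basis at each $\uq$. In case
{\rm(Z)}, if $A$ is the class of $(A_\nu)$, then
$\uL_\Lambda(\uq)=\lim_\cU T_\nu^{-1}\uL_{A_\nu}(T_\nu\uq)$. In case {\rm(P)},
on each closed cell cut out by the hyperplanes $q_i-q_j\in(\deg t)\bZ$, a
single basis is reduced and satisfies $L_{\ub_i}(\uq)=q_i+\deg b_{i,i}$ for
all $i$.
\end{lemma}

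\begin{proof}
In case (Z), integer points realizing the minima of $A_\nu$ at $T_\nu\uq$
define independent points of $\Lambda$. They form a reduced basis by
Minkowski's second theorem.

In case (P), take $\uq$ interior to the cell. For $\ux\ne0$, the maximum
defining $L_\ux(\uq)$ is attained at a unique index, which depends only on
$\ux$ and the cell. Choose a basis minimizing $\sum_jL_{\ub_j}(\uq)$; these
sums form a discrete set which is bounded below. If two basis vectors had the
same index, subtracting a monomial multiple of one from the other would lower
the sum. So we may assume that $\ub_i$ has index $i$. Then the diagonal term
dominates the determinant, and the basis is reduced on the whole cell.
\end{proof}

The ultrametric inequality shows that, for $g\in\GL_n(K)$ and $\ux\in K^n$,
\begin{equation}
\label{eq:close}
 L_{g\ux}(\uq)=L_\ux(\uq)\quad\text{if } \deg(g-I)_{i,j}<q_j-q_i
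 \text{ for all } i,j.
\end{equation}
For $c>0$, we say that $g$ is \emph{$c$-close} if all entries of $g-I$ have
degree at most $-c$. Such matrices form a group, and \eqref{eq:close} applies
to them whenever $\osc(\uq):=\max_{i,j}(q_i-q_j)<c$.

\subsection{Three reductions}
The first one moves a lattice into the family $\Lambda_\uxi$.

\begin{lemma}
\label{lem:place}
Let $\Lambda=BR^3$, where the entries of $B$ and $B^{-1}$ have degree at most
$0$, and let $X\in R$ have degree $m>0$. There exists $\uxi=(1,\xi_1,\xi_2)$
with $\deg\xi_i\le 0$ such that
$\uL_\Lambda(\uq)=\uL_{\Lambda_\uxi}(\uq+(-2m,m,m))$ whenever $\|\uq\|<m/2$.
\end{lemma}

\begin{proof}
We first find $\up,\up'\in R^3$ which extend to a basis of $R^3$, and whose
coordinates differ from those of $XB^{-1}\ue_2$ and $XB^{-1}\ue_3$ by elements
of degree at most $0$. In case (Z) we work term by term in $\bZ$. Choose
$p_1\ne0$, then $p_2$ prime to $p_1$, then $p_3,p_1',p_2'$ with
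$\Delta=p_1p_2'-p_2p_1'\neq0$. Modulo each prime factor of $\Delta$, at most
one class of $p_3'$ makes $\up\wedge\up'$ vanish, and we choose $p_3'$ outside
these classes. Thus, on two occasions, we must avoid one residue class modulo
each prime factor of a non-zero element. In case (P) this is done by adding a
constant. In case (Z), Legendre's sieve achieves it in any interval of a
suitable length $e^{o(T_\nu)}$.

The matrix $g$ with columns $\ue_1$, $B\up/X$, $B\up'/X$ is $m$-close, and
$g^{-1}\Lambda$ has a basis of the form $\uy,X\ue_2,X\ue_3$ with
$\deg y_1=-2m$. So $g^{-1}\Lambda=\diag(y_1,X,X)\Lambda_\uxi$ for some $\uxi$,
which we may reduce modulo $R$. Now apply \eqref{eq:close}.
\end{proof}

\begin{lemma}
\label{lem:dim}
Let $n>3$ and $m>0$. Let $\Lambda\subset K^n$ be a lattice with
$d(\Lambda)=0$,
\begin{equation}
\label{eq:dim}
 L_{\Lambda,n}(0)\le0 \et L_{\Lambda,3}(0,0,0,3m,\dots,3m)\le0.
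\end{equation}
There is a lattice $\Lambda'\subset K^3$ with $d(\Lambda')=0$ such that
$L_{\Lambda,j}(\uq,m,\dots,m)=L_{\Lambda',j}(\uq)$ for $j\le3$ and $\|\uq\|<m$.
\end{lemma}

\begin{proof}
Take three independent points given by the second inequality, and complete
them with $n-3$ points given by the first. The resulting matrix $B$ has
entries of degree at most $0$, so its columns are a basis of $\Lambda$. Its
lower left block has entries of degree at most $-3m$. Hence its diagonal
blocks $B'$ and $B''$ have determinants of degree $0$, and
$B=g\diag(B',B'')$ where $g$ satisfies the hypothesis of \eqref{eq:close} at
$(\uq,m,\dots,m)$. Take $\Lambda'=B'R^3$. Its minima at $\uq$ are less than
$m$, while those of $B''R^{n-3}$ at $(m,\dots,m)$ equal $m$.
\end{proof}

Two elementary facts about real points $\uxi$ will be needed.
\begin{itemize}
\item[(a)] Changing the $\xi_i$ by at most $e^{-2\|\uq\|}$ changes
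$\uL_{A_\uxi}(\uq)$ by $\cO(1)$.
\item[(b)] Replacing each $\xi_i$ by $\xi_i/d+a_i/d'$, with integers $a_i$ and
$d,d'\ge1$, changes $\uL_{A_\uxi}(\uq)$ by $\cO(\log dd')$.
\end{itemize}
Their analogues hold in case (P), with degrees in place of logarithms.

\begin{lemma}
\label{lem:single}
In case {\rm(Z)}, let $\uxi=(1,\xi_1,\dots,\xi_{n-1})\in K^n$ and let
$Q\subset\bR^n$ be finite. There is a real point $\uxi'$ such that
$(\uL_{\Lambda_\uxi}(\uq))_{\uq\in Q}$ is a limit point of
$(\uL_{A_{\uxi'}}(T\uq)/T)_{\uq\in Q}$ as $T\to\infty$.
\end{lemma}

\begin{proof}
Represent $\xi_i$ by $(\xi_{i,\nu})$. Pass to a subsequence on which the
limits in Lemma~\ref{lem:reduced} are ordinary limits for $\uq\in Q$, and
$T_{\nu+1}/T_\nu\to\infty$. By (a), we may assume that the $\xi_{i,\nu}$ are
rational numbers in $[0,1]$ with denominator $e^{\cO(T_\nu)}$. Put
$\xi_i'=\sum_{\nu\ge2}\xi_{i,\nu}/d_\nu$ with
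$d_\nu=\lceil\exp\sqrt{T_{\nu-1}T_\nu}\,\rceil$. At the point $T_\nu\uq$, the
terms after the $\nu$-th have an effect $\cO(1)$ by (a). The earlier terms and
the division by $d_\nu$ have an effect $o(T_\nu)$ by (b).
\end{proof}

\section{Notation and main results}
\label{sec:main}

\subsection{Systems}
By a \emph{$3$-system} we mean a continuous map
$\uP=(P_1,P_2,P_3)\colon\bR^3\to\bR^3$ with the following properties.
\begin{itemize}
\item[(S1)] On each cell cut out by the planes $q_i-q_j\in\bZ$, we have
$\uP(\uq)=\Phi(\uq+\uv)$ for some $\uv\in\bZ^3$ with $v_1+v_2+v_3=0$.
\item[(S2)] For $j=1,2$, the sum $P_1+\dots+P_j$ is locally convex on the set
where $P_j<P_{j+1}$.
\end{itemize}
Restriction to the plane where the first coordinate vanishes identifies these
maps with the integral $2$-parameter $3$-systems on $\bR^2$ of
\cite[Section~7]{R2026}. Indeed, when $\uv$ changes across an edge, two of the
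three affine functions are exchanged, and the inequalities imposed there say
that the smaller of the two components involved is convex across the edge.

\begin{theorem}
\label{thm:questions}
{\rm(i)} For almost every $A\in\GL_3(\bR)$, and for $A=A_\uxi$ with almost
every $\uxi$, there is no $3$-system $\uP$ such that $\uL_A-\uP$ is bounded.

{\rm(ii)} There is a $3$-system $\uP$ such that
$\uL_A(\uq)=\uP(\uq)+o(\|\uq\|)$ holds for no $A\in\GL_3(\bR)$.
\end{theorem}

\subsection{Main result}
For a finite set $Q\subset\bQ^n$, define the \emph{spectrum}
$\cS(Q)\subset(\bR^n)^Q$ as the set of all limit points of
\[
 \big(\uL_A(T\uq)/T\big)_{\uq\in Q}\quad(T\to\infty),
\]
where $A$ runs through $\GL_n(\bR)$. It depends only on the classes of the
maps $\uL_A$ modulo $o(\|\uq\|)$. A \emph{box} is a product of closed intervals
whose end points are rational or infinite.

For a finite set $F\subset\bZ[X_1,\dots,X_r]$, define the \emph{growth cone}
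$G(F)\subseteq[0,\infty)^r$ as the set of all limits
\[
 \lim_{\nu\to\infty}T_\nu^{-1}\big(\log|X_{1,\nu}|,\dots,\log|X_{r,\nu}|\big),
\]
where $T_\nu\to\infty$ and $(X_{1,\nu},\dots,X_{r,\nu})\in(\bQ^\times)^r$ is a
common zero of $F$ with denominator $e^{o(T_\nu)}$. Equivalently, $G(F)$ is the
set of points $(\deg X_1,\dots,\deg X_r)$ where $X$ is a zero of $F$ with
non-zero coordinates in some ring $R$ of type (Z). It is non-empty if and only
if $F$ has a zero in $(\bQ^\times)^r$.

\begin{theorem}
\label{thm:main}
Given $n\ge3$ and $F$, one can compute a finite set $Q\subset\bQ^n$, a box
$\cB\subset(\bR^n)^Q$ and a map $\pi\colon(\bR^n)^Q\to\bR^r$ such that
\[
 \pi\big(\cS(Q)\cap\cB\big)=G(F)\cap[0,1]^r.
\]
Each component of $\pi$ is an affine function of one coordinate, with rational
coefficients. The equality remains true if only the matrices $A_\uxi$ are
allowed in the definition of $\cS(Q)$.
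\end{theorem}

\begin{corollary}
\label{cor:main}
Fix $n\ge3$. Consider the assertions ``$\varphi\le0$ on $\cS(Q)\cap\cB$'',
where $\cB$ is a box and $\varphi$ is an affine function with rational
coefficients.
\begin{itemize}
\item[(i)] No algorithm decides which of these assertions are true.
\item[(ii)] One of them is equivalent to the weak form of Hall's conjecture:
for each $\varepsilon>0$, we have
$|x^3-y^2|\gg_\varepsilon|x|^{1/2-\varepsilon}$ for all integers $x,y$ with
$x^3\neq y^2$.
\item[(iii)] There is a set $Q$ for which $\cS(Q)$ is not semi-algebraic.
\end{itemize}
\end{corollary}

\subsection{Lacunary systems}
Consider case (P) with $\bF=\overline{\bQ}$ and $\deg t=1$. For
$\uxi=(1,\xi_1,\xi_2)$ with $\xi_1,\xi_2\in t^{-1}\bF[t^{-1}]$, put
\[
 \uP_\uxi=\uL_{\Lambda_\uxi}\et \uP^\infty_\uxi=\uL_{\Lambda_{\uxi'}}
 \quad\text{where}\quad \xi_i'=\sum_{\nu\ge1}\xi_i(t^{\nu!}).
\]
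We will see that $\uP_\uxi^\infty$ is a $3$-system. It is specified by finitely
many algebraic numbers. We call it \emph{realizable} if it equals
$\uL_A+o(\|\uq\|)$ for some $A\in\GL_3(\bR)$.

\begin{theorem}
\label{thm:H10}
An algorithm deciding from $\uxi$ whether $\uP^\infty_\uxi$ is realizable would
yield an algorithm deciding whether a polynomial with integer coefficients has
a rational zero.
\end{theorem}

The preprint \cite{OAI} announces that no algorithm of the latter kind exists.
Granting this, realizability is undecidable. None of our proofs depends on
that preprint.

\subsection{Proof of the main result}
The following statement is established in sections \ref{sec:chains} to
\ref{sec:construction}.

\begin{proposition}
\label{prop:key}
Given $F$, one can compute rational numbers $\kappa,\delta>0$, a finite list
$\cT$ of conditions $L_{\Lambda,j}(\uq)\in J$ with $\uq\in\bQ^3$ and $J$ a box
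in $\bR$, and quantities $\pi_1(\Lambda),\dots,\pi_r(\Lambda)$, each a rational
affine function of one of these $L_{\Lambda,j}(\uq)$, with the following
properties.
\begin{itemize}
\item[(i)] In case {\rm(Z)}, if a lattice $\Lambda\subset K^3$ with
$d(\Lambda)=0$ satisfies $\cT$, then $F$ has a zero $X\in R^r$ with
$\deg X_i=\pi_i(\Lambda)\in[0,\kappa]$ for all $i$.
\item[(ii)] In case {\rm(Z)}, or in case {\rm(P)} with $\deg t=\delta$, let
$X\in R^r$ be a zero of $F$ with $\deg X_i\in[0,\kappa]$ for all $i$. Then some
$\Lambda_\uxi$ with $\deg\xi_1,\deg\xi_2\le0$ satisfies $\cT$ and has
$\pi_i(\Lambda_\uxi)=\deg X_i$ for all $i$.
\end{itemize}
\end{proposition}

Theorem~\ref{thm:main} follows. For $n=3$, let $Q$ be the set of points
occurring in $\cT$, let $\cB$ be the box defined by $\cT$, and let
$\pi=\kappa^{-1}(\pi_1,\dots,\pi_r)$. For $n>3$, choose an integer $m$ larger
than the norms of these points, replace each $\uq$ by $(\uq,m,\dots,m)$, and add
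the conditions \eqref{eq:dim}.

A point of $\cS(Q)\cap\cB$ comes from a real matrix $A$ and a sequence
$(T_\nu)$. By Lemma~\ref{lem:reduced}, it is the family of minima of the
lattice $AR^n$ of type (Z), and $d(AR^n)=0$. By Lemma~\ref{lem:dim} and part
(i), its image under $\pi$ lies in $G(F)\cap[0,1]^r$.

Conversely, let $\theta\in G(F)\cap[0,1]^r$. As $G(F)$ is a cone, $F$ has a zero
with $\deg X_i=\kappa\theta_i$ in a ring of type (Z). Append $n-3$ zeros to the
point $\uxi$ given by (ii). The minima of the resulting lattice define a point
of $\cB$ which $\pi$ maps to $\theta$. By Lemma~\ref{lem:single}, this point
belongs to $\cS(Q)$ and comes from a matrix $A_{\uxi'}$. \qed

\section{Chains and their digits}
\label{sec:chains}

For $\ux\in K^3$ and $\uv\in\bR^3$, write $\ux\preceq\uv$ if $\deg x_i\le v_i$
for all $i$. For a lattice $\Gamma$, put
$\lambda_\Gamma(\uv)=L_{\Gamma,1}(-\uv)$. Thus $\lambda_\Gamma(\uv)\le0$ means
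that $\ux\preceq\uv$ for some non-zero $\ux\in\Gamma$, while
$\lambda_\Gamma(\uv)\ge0$ means that no non-zero $\ux\in\Gamma$ satisfies all
three inequalities strictly. In this section, $M\ge1$ and $h\ge M+3$ are
integers.

\begin{definition}
A lattice $\Gamma\subset K^3$ with $d(\Gamma)=1$ \emph{carries a chain of
length $M$} if
\begin{gather}
 \lambda_\Gamma(m,-m,m-h)\le0\quad(0\le m\le M+1),\label{eq:chain1}\\
 \lambda_\Gamma(m+\tfrac14,-m-\tfrac34,0)\le0\le\lambda_\Gamma(m+1,-m,0)
 \quad(0\le m\le M).\label{eq:chain2}
\end{gather}
A \emph{chain} is then any choice of non-zero points
$\ux_m\preceq(m,-m,m-h)$ and $\uy_m\preceq(m+\frac14,-m-\frac34,0)$ of $\Gamma$,
for $m$ in these ranges.
\end{definition}

\begin{lemma}
\label{lem:chain}
For any chain, $\ux_m,\ux_{m+1},\uy_m$ is a basis of $\Gamma$ for
$0\le m\le M$. After multiplying the $\uy_m$ by units, we have
\begin{equation}
\label{eq:rec}
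 \ux_{m+1}=s_m\ux_m-a_m\ux_{m-1}\et\uy_m=\uy_{m-1}+c_m\ux_m\quad(1\le m\le M),
\end{equation}
where $a_m\in k^\times$, $s_m,c_m\in R$, $\deg s_m=1$ and $\deg c_m\le\frac14$.
Moreover,
\begin{equation}
\label{eq:read}
 \lambda_\Gamma(m-\tfrac14,-m-\tfrac34,0)=\max\{0,\deg c_m+\tfrac14\}
 \quad(1\le m\le M).
\end{equation}
\end{lemma}

We call $c_1,\dots,c_M$ the \emph{digits} of $\Gamma$. By \eqref{eq:read}, their
degrees can be read from the first minimum.

\begin{proof}
Since $\lambda_\Gamma(m+1,-m,0)\ge0$, we have $\deg x_{m+1,1}=m+1$,
$\deg x_{m,2}=-m$ and $\deg y_{m,3}=0$. The product of these three entries
dominates the determinant of $\ux_m,\ux_{m+1},\uy_m$. So these points form a
reduced basis at $-(m+1,-m,0)$, with all three values equal to $0$.

The determinant of $\ux_{m-1},\ux_m,\ux_{m+1}$ has degree at most
$M+3-h<d(\Gamma)$, so it vanishes. Hence $\Pi=R\ux_m+R\ux_{m+1}$ is independent
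of $m$. This gives the first relation in \eqref{eq:rec}, and the first
coordinate shows that $\deg s_m=1$. Each $\uy_m$ generates $\Gamma/\Pi$, so we
may assume that $\uy_m-\uy_{m-1}=c_m\ux_m+c\,\ux_{m+1}$. This point is
$\preceq(m+\frac14,-m+\frac14,0)$. By \eqref{eq:reduced}, both coefficients have
degree at most $\frac14$, and then the first coordinate forces $c=0$.

Let $\uv=(m-\frac14,-m-\frac34,0)$. By \eqref{eq:rec}, $L_{\uy_m}(-\uv)$ is the
right hand side of \eqref{eq:read}, which is at most $\frac12$. Suppose that
$\uz\in\Gamma$ has $L_\uz(-\uv)\le\frac12$, and write $\uz=u\uy_m+\uz'$ with
$\uz'\in\Pi$. By \eqref{eq:reduced}, the three coefficients of $\uz$ have degree
at most $\frac12$. So $\uz'\preceq(m+\frac34,-m-\frac14,-1)$, and $\uz'=0$ by
\eqref{eq:chain2}. Thus $\uz$ is a multiple of $\uy_m$, which proves
\eqref{eq:read}.
\end{proof}

An additional short point yields a recurrence involving the digits.

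\begin{lemma}
\label{lem:window}
Let $\uw\in\Gamma$ satisfy $\uw\preceq(\rho,\rho-M,\rho)$ for some $\rho\ge0$.
There are $u,\alpha_0,\dots,\alpha_M\in R$ and units $\omega_0,\dots,\omega_M$
with $\omega_m=a_m\omega_{m-1}$ such that
\begin{gather}
 \uw=u\uy_m+\omega_m^{-1}(\alpha_m\ux_{m+1}-\alpha_{m+1}\ux_m)
  \quad(0\le m<M),\label{eq:w}\\
 \alpha_{m+1}-s_m\alpha_m+a_m\alpha_{m-1}=u\,\omega_mc_m
  \quad(0<m<M).\label{eq:alpha}
\end{gather}
We have $\deg\alpha_m\le\rho-\frac34$, and even $\deg\alpha_m\le\rho-1$ if
$\deg y_{m,1}\le m$. Finally $\deg u\le\rho$, with equality if $\deg w_3=\rho$.
\end{lemma}

\begin{proof}
Let $[\,\cdot,\cdot,\cdot\,]$ be the determinant with respect to a basis of
$\Gamma$. Define $u$ by $\uw\equiv u\uy_0\pmod\Pi$, and put
$\omega_m=[\ux_m,\ux_{m+1},\uy_m]$ and $\alpha_m=[\ux_m,\uw,\uy_m]$. By
\eqref{eq:rec}, we have $\omega_m=a_m\omega_{m-1}$ and
\[
 [\ux_{m+1},\uw,\uy_m]=\alpha_{m+1},\qquad
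 [\ux_{m-1},\uw,\uy_m]=\alpha_{m-1}-u\,\omega_{m-1}c_m.
\]
Then \eqref{eq:w} is Cramer's rule, and \eqref{eq:alpha} follows by applying
$[\,\cdot,\uw,\uy_m]$ to the first relation in \eqref{eq:rec}. In the ordinary
determinant of $\ux_m,\uw,\uy_m$, the term $x_{m,2}w_3y_{m,1}$ has degree at most
$\rho-m+\deg y_{m,1}$, and the five other terms have degree at most $\rho$. As
$d(\Gamma)=1$, this gives the bounds for $\alpha_m$. The third coordinate of
\eqref{eq:w} gives the assertion on $u$.
\end{proof}

\section{From successive minima to equations}
\label{sec:equations}

\subsection{Admissible digits}
For triples $\ua$ and $\ub$, put $\langle\ua,\ub\rangle=a_1b_3+a_2b_2+a_3b_1$.
We say that $\ub\in R^3$ has the \emph{shape} of
$\ua\in\bZ[X_1,\dots,X_r]^3$ if $b_j=0$ whenever $a_j$ is the constant $0$, and
$b_j$ is a unit whenever $a_j$ is the constant $1$.

\begin{lemma}
\label{lem:staudt}
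Given $F$, one can compute $\ua_1,\dots,\ua_p\in\bZ[X_1,\dots,X_r]^3$, with
$\ua_i=(X_i,0,1)$ for $i\le r$, and a set $E$ of pairs of distinct indices, with
the following properties.
\begin{itemize}
\item[(i)] At any zero of $F$, we have $\langle\ua_i,\ua_j\rangle=0$ for all
$\{i,j\}\in E$.
\item[(ii)] Suppose that $\ub_1,\dots,\ub_p\in R^3$ have the shapes of
$\ua_1,\dots,\ua_p$ and that $\langle\ub_i,\ub_j\rangle=0$ for all
$\{i,j\}\in E$. Then $F$ has a zero $X$ with $X_i\in k^\times b_{i,1}$ for all
$i\le r$.
\end{itemize}
\end{lemma}

\begin{proof}
This is von Staudt's construction. View triples as points or lines of the
projective plane over $K$, incidence being orthogonality. With auxiliary
unknowns, each a polynomial in $X$, the system $F=0$ becomes a list of equations
of the forms $z=1$, $z=x+y$ and $z=xy$.

Start with the frame $(1,0,0)$, $(0,1,0)$, $(0,0,1)$, $(1,1,1)$ and with a point
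$(x,0,1)$ for each unknown $x$. Joins and intersections give $(1,0,1)$,
$(0,1,1)$ and $(-1,1,0)$. Projecting $(x,0,1)$ from $(0,1,0)$, $(0,1,1)$ and
$(-1,1,0)$ onto lines of the frame gives $(x,1,1)$, $(-x,1,0)$ and $(0,x,1)$
respectively. The equation $z=x+y$ (resp.\ $z=xy$) says that $(z,0,1)$ is on the
line joining $(-x,1,0)$ to $(y,1,1)$ (resp.\ to $(0,y,1)$). The equation $z=1$
says that it is on the line joining $(0,1,0)$ to $(1,1,1)$.

Whatever the values of the unknowns, only distinct points are joined and only
distinct lines are intersected. Each point or line has polynomial coordinates,
one of which can be taken to be $1$. Let the $\ua_i$ be these points and lines,
and let $E$ list the incidences used. Then (i) is clear. In (ii), the $\ub_i$ are
non-zero, and a diagonal change of coordinates with unit entries puts the frame
in standard position. The incidences then determine the whole configuration from
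the points $(x,0,1)$, where $x\in R$, and they force the equations.
\end{proof}

Let $d\ge1$ bound the total degrees of the coordinates of the $\ua_i$. Put
\begin{gather*}
 n_i=5\cdot4^i\ \ (1\le i\le p),\qquad
 S=\{\pm n_i+j\,;\,1\le i\le p,\ |j|\le1\},\qquad \ell=n_p+1,\\
 D=6\ell,\quad N=4D+2\ell+1,\quad M=2N+8,\quad h=8M,\quad
 \delta=\frac1{4M},\quad\kappa=\frac1{8d}.
\end{gather*}
Let $C(Z)=\sum_{j\in S}C_jZ^j$ be a Laurent polynomial, and let
$\ub_i=(C_{n_i-1},C_{n_i},C_{n_i+1})$. For $i\neq j$, the coefficient of
$Z^{n_i+n_j}$ in $C^2$ is
\begin{equation}
\label{eq:square}
 (C^2)_{n_i+n_j}=2\langle\ub_i,\ub_j\rangle.
\end{equation}
Indeed, suppose that $(\pm n_a+e)+(\pm n_b+e')=n_i+n_j$ with $|e|,|e'|\le1$.
Reduction modulo $5$ gives $e+e'=0$. Reduction modulo $3$ then shows that both
signs are positive, and so $\{a,b\}=\{i,j\}$.

We say that a sequence $c_1,\dots,c_N$ in $R$ is \emph{admissible} if
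\begin{itemize}
\item $c_{2D}$ is a unit, and $c_m=0$ unless $m=2D$, $m-3D\in S$ or
$|m-4D|\le2\ell$;
\item $c_{4D+n_i+n_j}=0$ for each $\{i,j\}\in E$;
\item $(c_{3D+n_i-1},c_{3D+n_i},c_{3D+n_i+1})$ has the shape of $\ua_i$ for each
$i\le p$, and $0\le\deg c_{3D+n_i-1}\le\kappa$ for each $i\le r$.
\end{itemize}

\subsection{The conditions}
Let $\sigma(x_1,x_2,x_3)=(Hx_3,x_2,x_1/H)$, where $H\in K$ has degree $h$. This
involution preserves the relation $\ux\preceq(m,-m,m-h)$. Let $\tau$ be a
diagonal matrix whose entries have degrees $N+4-\delta$, $-N-3$ and $1+\delta$.
To a lattice $\Lambda\subset K^3$ with $d(\Lambda)=1$ we attach
\[
 \Lambda_1=\sigma\Lambda,\qquad\Lambda_2=\Lambda,\qquad
 \Lambda_3=\sigma\tau\Lambda^*.
\]
They satisfy $d(\Lambda_i)=1$. Consider the following conditions.
\begin{itemize}
\item[(T0)] $\Lambda_1$ and $\Lambda_2$ carry chains of length $M$, and
$\Lambda_3$ carries a chain of length $N$.
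\item[(T1)] The digits of $\Lambda_1$ are units,
$\lambda_{\Lambda_1}(0,-1,0)\le0$, and $\lambda_{\Lambda_1}(1,1-M,1)\le0$.
\item[(T2)] The $m$-th digit of $\Lambda_2$ has degree $(m-1)\delta$ for each
$m$, and
$\lambda_{\Lambda_2}(-M,-M,1+\delta)\le0\le\lambda_{\Lambda_2}(-1,-1,1+\delta)$.
\item[(T3)] The digits of $\Lambda_3$ form an admissible sequence, and
$\lambda_{\Lambda_3}(D,D-N,D)\le0$.
\end{itemize}
By \eqref{eq:dual} and \eqref{eq:read}, they amount to a computable finite list
of conditions $L_{\Lambda,j}(\uq)\in J$, with $j\in\{1,3\}$, $\uq\in\bQ^3$ and
$\|\uq\|<2h$. This list does not depend on the choice of $H$ and $\tau$. For
$i\le r$, let $\pi_i(\Lambda)$ be the degree of the digit of index $3D+n_i-1$ of
$\Lambda_3$. Under these conditions, it is an affine function of one minimum.

\begin{proposition}
\label{prop:sound}
In case {\rm(Z)}, if $\Lambda$ satisfies {\rm(T0)--(T3)}, then $F$ has a zero
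$X\in R^r$ with $\deg X_i=\pi_i(\Lambda)$ for all $i$.
\end{proposition}

\begin{proof}
Choose a chain $(\ux_m),(\uy_m)$ in $\Lambda_2$. The points $\sigma\ux_m$ are
part of a chain in $\Lambda_1$, with the same coefficients $s_m$ and $a_m$. The
symbols $u,\alpha_m,\omega_m,c_m$ below refer each time to the lattice to which
Lemma~\ref{lem:window} was last applied.

\medskip
\textbf{Step 1.} We show that the $s_m$ are affine functions of a single
element. By (T1), we may choose the chain of $\Lambda_1$ so that its point
$\uy_0$ is $\preceq(0,-1,0)$. As its digits are units, all its points $\uy_m$
then have $\deg y_{m,1}\le m$. Apply Lemma~\ref{lem:window} with $\rho=1$ to a
non-zero point $\uw\in\Lambda_1$ given by (T1). All the $\alpha_m$ lie in $k$.

If $\deg u<1$, then \eqref{eq:alpha} gives $\alpha_m=0$ for $0<m<M$, hence $u=0$
and $\uw=0$, which is false. So $\deg u=1$. Now \eqref{eq:alpha} shows that
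$\alpha_m\ne0$ and $s_m\in k^\times u+k$ for $0<m<M$. Put $s=u$. After
multiplying the $\ux_m$ by units, we obtain
\[
 s_m=s-b_m\quad\text{with }b_m\in k\quad(0<m<M).
\]

\textbf{Step 2.} We show that the recurrence has constant coefficients. By (T2),
there is a non-zero point $\uw\preceq(-M,-M,1+\delta)$ in $\Lambda_2$. As
$\lambda_{\Lambda_2}(-1,-1,1+\delta)\ge0$, we have $\deg w_3=1+\delta$, and $\uw$
is primitive, that is, not divisible in $\Lambda_2$ by a non-unit. Apply
Lemma~\ref{lem:window} with $\rho=1+\delta$, and put
$\beta_m=\alpha_{m+1}+b_m\alpha_m+a_m\alpha_{m-1}$. Then $\deg u=1+\delta$, the
$\alpha_m$ and $\beta_m$ have degree at most $\frac14+\delta$, and
\[
 \beta_m-s\alpha_m=u\,\omega_mc_m\quad(0<m<M).
\]
Since $c_1$ is a unit, $u=\chi-\mu s$ with $\chi,\mu\in R$ and
$\deg\chi\le\frac14+\delta$. So $\deg\mu=\delta$. In the equality
$\beta_m-\chi\omega_mc_m=s(\alpha_m-\mu\omega_mc_m)$, the left side has degree
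less than $1$, so both sides vanish. Hence
\begin{equation}
\label{eq:mu}
 \alpha_m=\mu\,\omega_mc_m\et\mu\beta_m=\chi\alpha_m\quad(0<m<M).
\end{equation}

By \eqref{eq:w}, a common divisor of $\mu$ and $\chi$ divides $\uw$. Thus
$\mu R+\chi R=R$. By induction on $j$, \eqref{eq:mu} then shows that $\mu^j$
divides $\alpha_m$ for $j\le m\le M-j$. As $\deg\alpha_m=m\delta$ by
\eqref{eq:mu} and (T2), we get $\alpha_m=e_m\mu^m$ with $e_m\in k^\times$ for
$1\le m\le M/2=N+4$. Substitution in \eqref{eq:mu} gives
\[
 \chi=\frac{e_{m+1}}{e_m}\mu^2+b_m\mu+\frac{a_me_{m-1}}{e_m}
 \quad(2\le m\le N+3).
\]
Since $1,\mu,\mu^2$ are linearly independent over $k$, the three coefficients do
not depend on $m$. Replace $s$ by $s-b_2$ and $\mu$ by $\mu e_3/e_2$. Then, for
some $a\in k^\times$,
\begin{equation}
\label{eq:const}
\begin{gathered}
 s_m=s\et a_m=a\quad(3\le m\le N+3),\\
 \alpha_{m+1}=\mu\alpha_m\ \ (2\le m\le N+3),\qquad
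 a\,c_{m+1}=\mu c_m\ \ (2\le m\le N+2).
\end{gathered}
\end{equation}

\textbf{Step 3.} We transfer the recurrence to $\Lambda_3$. Let
$\ux'_0,\dots,\ux'_{N+1}$ be the first sequence of a chain in $\Lambda_3$. For
$2\le m\le N+3$, the point $\ux_m^*=(\sigma\tau)^{-1}\ux'_{N+3-m}$ is primitive
in $\Lambda^*$, and
\[
 \ux_m^*\preceq(-m-1+\delta,\ m,\ N-h).
\]
Its scalar products with $\uy_m$ and with the point $\uw$ of Step~2 have negative
degree, so they vanish. By \eqref{eq:w} and \eqref{eq:const}, it follows that
$\ux_m^*\cdot\ux_{m+1}=\mu\,\ux_m^*\cdot\ux_m$. As $\ux_m^*$ is primitive, we may
multiply it by a unit so that its products with $\ux_m,\ux_{m+1},\uy_m$ are
$1,\mu,0$. For $3\le m\le N+2$, the relations \eqref{eq:rec} and
\eqref{eq:const} then give
\begin{align*}
 \ux^*_{m-1}\cdot\ux_m&=\mu, & a\,\ux^*_{m+1}\cdot\ux_m&=s-\mu,\\
 \ux^*_{m-1}\cdot\uy_m&=\mu c_m, & a\,\ux^*_{m+1}\cdot\uy_m&=-\mu c_m.
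\end{align*}
So $\ux^*_{m-1}-s\ux_m^*+a\ux^*_{m+1}$ is orthogonal to $\ux_m$, $\uy_m$ and
$\uw$. These points are independent because $\alpha_m\ne0$. We conclude that
\[
 \ux'_{j+1}=s\ux'_j-a\ux'_{j-1}\quad(1\le j\le N).
\]

\textbf{Step 4.} We extract the equations. Apply Lemma~\ref{lem:window} to
$\Lambda_3$, with length $N$, with $\rho=D$ and with a non-zero point $\uw$ given
by (T3). We get $\deg u\le D$, $\deg\alpha_m\le D-\frac34$ and
\begin{equation}
\label{eq:D}
 \alpha_{m+1}-s\alpha_m+a\alpha_{m-1}=u\,\omega_mc_m\quad(0<m<N).
\end{equation}
The right side vanishes for $m<2D$. By induction on $j$, it follows that
$\deg\alpha_m\le D-\frac34-j$ for $j\le m\le2D-j$. Thus $\alpha_D=0$.

The sequence $c_m'=\omega_mc_m/(\omega_{2D}c_{2D})$ is admissible. Put
\[
 C(Z)=\sum_{j\in S}c'_{3D+j}Z^j\et C'(Z)=\sum_{|j|\le2\ell}c'_{4D+j}Z^j.
\]
Let $z\in K$ be the root of $aZ^2-sZ+1$ of degree $-1$, and let
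$f=1+z^DC(z)+z^{2D}C'(z)$. The product of the left side of \eqref{eq:D} by $z^m$
is $W_m-W_{m-1}$, where $W_m=z^m\alpha_{m+1}-az^{m+1}\alpha_m$. Summing over
$D<m<N$ gives
\[
 u\,\omega_{2D}c_{2D}\,z^{2D}f=W_{N-1}-z^D\alpha_{D+1},
 \qquad\deg W_{N-1}<-3D-2\ell.
\]
Hence $\deg(u-\gamma z^{-D}/f)<-D-2\ell$ for a unit multiple $\gamma$ of
$\alpha_{D+1}$. If $\gamma=0$, then $u=0$ and $\uw=0$ by \eqref{eq:w}. So
$\gamma\neq0$, and $\gamma$ is a unit because $\deg u\le D$. Now expand $1/f$. As
the digits have degree at most $\frac14$, we find that $z^{-D}/f$ differs from
\begin{equation}
\label{eq:expansion}
 z^{-D}-C(z)+z^D\big(C(z)^2-C'(z)\big)
\end{equation}
by an element of degree at most $-2D+3\ell+\frac34<-D-2\ell$.

Since $z^{-1}$ and $az$ are the roots of $Z^2-sZ+a$, we have
$z^{-j}+a^jz^j\in R$ for each $j\ge1$. So, modulo $R$, the expression
\eqref{eq:expansion} equals a sum $\Sigma=\sum_{j=1}^{D+2\ell}r_jz^j$ with
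$r_j\in R$, $\deg r_j\le\frac12$, and $r_{D+j}=(C^2-C')_j$ for $j>0$. By the
above, $\deg(\Sigma-u')<-D-2\ell$ for some $u'\in R$. As $\deg\Sigma<0$, we have
$u'=0$. But the non-zero terms of $\Sigma$ have distinct degrees, all at least
$-D-2\ell$. So all the $r_j$ vanish.

Thus $(C^2)_{n_i+n_j}=C'_{n_i+n_j}=0$ for each $\{i,j\}\in E$. The conclusion
follows from \eqref{eq:square} and Lemma~\ref{lem:staudt}\,(ii).
\end{proof}

\section{From equations to successive minima}
\label{sec:construction}

Let $X$ be a zero of $F$ as in Proposition~\ref{prop:key}\,(ii). We construct
three lattices satisfying (T1), (T2) and (T3) separately, and then glue them
together.

Choose $s,\mu\in R$ of degrees $1$ and $\delta$, and let $\epsilon\in K$ be the
root of $Z^2-sZ+1$ of degree $1$. The points
$\uf_m=(\epsilon^m,\epsilon^{-m},0)$ satisfy $\uf_{m+1}+\uf_{m-1}=s\uf_m$. By a
\emph{model} we mean a lattice
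\[
 \Gamma(\uy)=R\uf_0+R\uf_1+R\uy
 \quad\text{with}\quad\uy=(\eta_1,\eta_2,1)\preceq(M,M,0).
\]
It has $d(\Gamma(\uy))=1$. Suppose that the coset $\uy+R\uf_0+R\uf_1$ contains
points $\uy_m\preceq(m+\frac14,-m-\frac34,0)$ for $0\le m\le M$. Then
$\uf_m,\uf_{m+1},\uy_m$ is a reduced basis at $-(m+1,-m,0)$ with values $0$, so
$\Gamma(\uy)$ carries the chain $(\uf_m),(\uy_m)$. In particular, if
$\uy=(\sum_{j\ge1}c_j\epsilon^j,0,1)$ with $c_j\in R$ of degree at most $\frac14$,
the points $\uy_m=\uy-\sum_{j>m}c_j\uf_j$ give a chain with digits $c_j$.

\subsection{The three models}
Let $\Gamma_1$ be the model of this last kind with $c_1=\dots=c_M=1$. It contains
$\uy_0\preceq(0,-1,0)$ and
\[
 (s-2)\uy+\uf_M-\uf_{M+1}=(1-\epsilon,\ \epsilon^{-M}-\epsilon^{-M-1},\ s-2).
\]
So it has the properties required of $\Lambda_1$ in (T0) and (T1).

Let $\Gamma_2=\Gamma(\uy_0)$, where now
\[
 \uy_m=\Big(\frac{\mu^m\epsilon^m}{\mu-\epsilon^{-1}},\
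       \frac{\mu^m\epsilon^{-m}}{\mu-\epsilon},\ 1\Big)\quad(m\ge0).
\]
We have $\uy_m-\uy_{m-1}=\mu^{m-1}\uf_m$, so these points give a chain with digits
$\mu^{m-1}$. Put $u=\mu^2-s\mu+1$ and
\[
 \uw=u\uy_0+\uf_1-\mu\uf_0=(0,0,u),\qquad
 \uf_m^*=\Big(\epsilon^{-m}\frac{\mu-\epsilon^{-1}}{\epsilon-\epsilon^{-1}},\
   \epsilon^m\frac{\epsilon-\mu}{\epsilon-\epsilon^{-1}},\ 0\Big).
\]
The products of $\uf_m^*$ with $\uf_m,\uf_{m+1},\uy_m$ are $1,\mu,0$, so
$\uf_m^*\in\Gamma_2^*$. As $\uf_0,\uy_0,\uw$ is a basis of $\Gamma_2$ and
$\uf_1^*\cdot\uy_0=-1$, the points $\uf_0^*,\uf_1^*$ generate
$\Gamma_2^*\cap\uw^\perp$. A point of $\Gamma_2$ whose first two coordinates have
degree less than $-1$ is orthogonal to both, hence is a multiple of $\uw$. So
$\Gamma_2$ has the properties required of $\Lambda_2$.

We now fix $H=\epsilon^h$, and we define $\tau$ to be the diagonal matrix with
third entry $u$ such that $\tau\uf^*_m=\uf_{N+3-m}$ for all $m$. Its entries have
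the prescribed degrees. The basis dual to $\uf_0,\uy_0,\uw$ has entries of degree
at most $\delta$, and its last vector has third coordinate $1/u$. Therefore
$\tau\Gamma_2^*$ is also a model.

Finally, let $C(Z)=C(1/Z)$ be the Laurent polynomial supported on $S$ with
$(C_{n_i-1},C_{n_i},C_{n_i+1})=\ua_i(X)$ for each $i$. Its coefficients have degree
at most $\frac18$. Let $\Gamma_3=\Gamma(\uy)$ with $\uy=(c(\epsilon),0,1)$, where
\[
 c(Z)=\sum_jc_jZ^j=Z^{2D}+Z^{3D}C+Z^{4D}(C^2-1).
\]
Its digits $c_j$ are admissible by \eqref{eq:square} and
Lemma~\ref{lem:staudt}\,(i), and $c_{3D+n_i-1}=X_i$ for $i\le r$. We have
\[
 (Z^D-C+Z^{-D})\,c(Z)=Z^D+Z^{4D}(2C-C^3)+Z^{5D}(C^2-1).
\]
Write the right side as $Z^D+\sum_jr_jZ^j$, where $j\ge4D-3\ell$ and
$\deg r_j<1$. By symmetry, $u'=\epsilon^D-C(\epsilon)+\epsilon^{-D}$ lies in $R$.
The non-zero point $u'\uy-\sum_jr_j\uf_j$ of $\Gamma_3$ is
$\preceq(D,1-4D+3\ell,D)$, and $1-4D+3\ell\le D-N$. So $\Gamma_3$ has the
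properties required of $\Lambda_3$.

\subsection{Gluing}

\begin{lemma}
\label{lem:glue}
For any models $\Gamma$ and $\Gamma'$, there are $6M$-close matrices $g$ and $g'$
such that $\sigma g\Gamma=g'\Gamma'$ and $g\uf_m\preceq(m,-m,m-h)$ for
$0\le m\le M+1$.
\end{lemma}

\begin{proof}
Write $\Gamma=\Gamma(\uy)$ and $\Gamma'=\Gamma(\uy')$. For $m\in\bZ$, put
\[
 \ux_m=\epsilon^{m-h}(\uy+\sigma\uy')+(\epsilon^{-m}-\epsilon^{m-2h})\ue_2
      =\uf_m+\epsilon^{m-h}\uz,
\]
where
$\uz=(\eta_1,\ \eta_2+\eta_2'-\epsilon^{-h},\ 1+\epsilon^{-h}\eta_1')\preceq(M,M,0)$.
The map $g\colon\ux\mapsto\ux+\epsilon^{-h}(x_1-\eta_1x_3)\uz$ is $6M$-close. It
fixes $\uy$ and sends $\uf_m$ to $\ux_m$, which satisfies the stated bound. As
$\ux_h=\uy+\sigma\uy'$, we get
\[
 g\Gamma=R\ux_0+R\ux_1+R\uy=R\ux_0+R\ux_1+R\,\sigma\uy'.
\]
Exchanging $\uy$ and $\uy'$ replaces $\ux_m$ by $\sigma\ux_m$. So the
corresponding map $g'$ satisfies $g'\Gamma'=\sigma g\Gamma$.
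\end{proof}

The lemma provides $6M$-close matrices with
\[
 \sigma g_1\Gamma_2=g_1'\Gamma_1\et\sigma g_3\tau\Gamma_2^*=g_3'\Gamma_3.
\]
We must combine these two perturbations of $\Gamma_2$. The degrees of the entries
of $\tau$ differ by at most $M$. So the inverse transpose $g_2$ of
$\tau^{-1}g_3\tau$ is $5M$-close. Gaussian elimination gives
$g_1g_2^{-1}=U^{-1}V$ with $U$ upper triangular, $V$ lower triangular, and both
$5M$-close. Then $U'=\tau\,{}^tV^{-1}\tau^{-1}$ is upper triangular and
$4M$-close. Define
\[
 \Lambda=Ug_1\Gamma_2=Vg_2\Gamma_2.
\]
We have $d(\Lambda)=1$ and $\tau\Lambda^*=U'g_3\tau\Gamma_2^*$, so
\[
 \Lambda_1=(\sigma U\sigma)g_1'\Gamma_1,\qquad
 \Lambda_2=Ug_1\Gamma_2,\qquad
 \Lambda_3=(\sigma U'\sigma)g_3'\Gamma_3.
\]
Conjugation by $\sigma$ multiplies the entry $(i,j)$ of a matrix by $H^{i-j}$ and
moves it to the position $(4-i,4-j)$. As $U$ and $U'$ are upper triangular, it
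follows that each $\Lambda_i$ is the image of $\Gamma_i$ under a $4M$-close matrix.

Apart from those in \eqref{eq:chain1}, all points $\uv$ at which (T0)--(T3)
evaluate some $\lambda_{\Lambda_i}$ satisfy $\osc(\uv)<4M$. At these points,
$\lambda_{\Lambda_i}=\lambda_{\Gamma_i}$ by \eqref{eq:close}. As for
\eqref{eq:chain1}, we have $m\ge-m\ge m-h$, so $U$ and $U'$ preserve the relation
$\ux\preceq(m,-m,m-h)$. Thus the points $\sigma Ug_1\uf_m$, $Ug_1\uf_m$ and
$\sigma U'g_3\uf_m$ show that \eqref{eq:chain1} holds in the three lattices. Hence
$\Lambda$ satisfies (T0)--(T3), and $\pi_i(\Lambda)=\deg X_i$ for all $i$.

\subsection{Proof of Proposition~\ref{prop:key}}
Put $\uq^*=(1-10h,5h,5h)$. We obtain $\cT$ from (T0)--(T3) by replacing each
minimum $L_{\Lambda,j}(\uq)$ by $L_{\Lambda,j}(\uq+\uq^*)$, and we make the same
replacement in the $\pi_i$. If a lattice with $d=0$ satisfies $\cT$, then its image
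under a diagonal matrix with degrees $\uq^*$ has $d=1$ and satisfies (T0)--(T3).
So (i) follows from Proposition~\ref{prop:sound}.

The lattice $\Lambda$ just constructed has a reduced basis at $(-1,0,0)$ with values
$0$. So Lemma~\ref{lem:place} applies to $\diag(1/s,1,1)\Lambda$ with $m=5h$. It
gives $\uxi$ such that $\uL_\Lambda(\uq)=\uL_{\Lambda_\uxi}(\uq+\uq^*)$ for
$\|\uq\|<2h$. This proves (ii). \qed

\section{Proof of Theorem~\ref{thm:questions}\,(i)}
\label{sec:cubic}

The obstruction comes from Shanks's simplest cubic fields \cite{Sh}. Their minima
form a triangular pattern which is very slightly rotated with respect to the
directions allowed in a $3$-system.

In this section, $N$ is a large integer and $\ell=\log N$. Let $\theta=N+\cO(1)$ be
the largest root of $Z^3-NZ^2-(N+3)Z-1$. Its conjugates are
\[
 \theta_1=\theta,\qquad\theta_2=-1-1/\theta,\qquad\theta_3=-1/(\theta+1).
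\]
They embed $\bZ[\theta]$ in $\bR^3$ as a lattice of covolume $\asymp N^2$. Let
$\uL$ be the corresponding map of minima. For a unit $\eta$, let $\Log\eta$ be the
vector of logarithms of the absolute values of its conjugates. The map $\uL$ is
invariant under translation by the group $\Omega$ generated by
\[
 \Log\theta=\ell(1,0,-1)+\cO(1)\et\Log(\theta+1)=\ell(1,-1,0)+\cO(1).
\]

\begin{lemma}
\label{lem:pattern}
If $\osc(\uq)\le\ell$, and $\med\uq$ is the middle coordinate of $\Phi(\uq)$, then
\begin{align*}
 \uL(\uq)&=(\max\uq,\ \ell+\min\uq,\ \ell+\med\uq)+\cO(1),\\
 \uL(\uq-\ell\ue_1)&=(\med\uq,\ \max\uq,\ \ell+\min\uq)+\cO(1),
\end{align*}
with absolute implied constants.
\end{lemma}

\begin{proof}
Let $\uv\in\bZ^3$ with $v_1+v_2+v_3=2$ and $\|\uv\|\le2$. For $i=1,2,3$, there is a
unit $\eta_i$ with $\Log\eta_i=\ell(\uv-(1,1,1)+\ue_i)+\cO(1)$. The diagonal term
dominates their determinant, so they are independent. If
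$\osc(\up+\ell\uv)\le\ell$, the least $t$ for which $\eta_i$ satisfies the
inequalities defining $\uL(\up)$ is $p_i+\ell v_i+\cO(1)$. By Minkowski's second
theorem, it follows that $\uL(\up)=\Phi(\up+\ell\uv)+\cO(1)$ (compare
\cite[Lemma~2.2]{R2026}). For the first formula, take $\up=\uq$ and
$\uv=(1,1,1)-\ue_i$ with $q_i$ maximal. For the second, take $\up=\uq-\ell\ue_1$ and
$\uv=\ue_1+\ue_i$ with $q_i$ minimal.
\end{proof}

\begin{proposition}
\label{prop:cubic}
Let $C\ge1$. If $N$ is large enough, there is no $3$-system $\uP$ and no $c\in\bR$
such that $\|\uP+(c,c,c)-\uL\|\le C$ on $\bR^3$.
\end{proposition}

\begin{proof}
Suppose the contrary, and absorb $c$ into $\uP$. Put
\[
 \ug_1=\ell\ue_1,\qquad\ug_2=\ug_1-\Log(\theta+1),\qquad\ug_3=\ug_1-\Log\theta,
\]
so that $\ug_l=\ell\ue_l+\cO(1)$ for $l=1,2,3$. Let $W$ be the convex set defined by
$\osc(\uq)<3\ell/4$.

Let $\uu\in\Omega$. By Lemma~\ref{lem:pattern}, we have $P_1<P_2$ on $\uu+W$. So
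$P_1$ is convex there, with gradients among $\ue_1,\ue_2,\ue_3$. Comparing it with
$L_1$ at $\uu$ and at the points $\uu+\frac\ell2\ue_i$, we find that
\[
 P_1(\uq)=\max_i\big(q_i-u_i-a_i(\uu)\big)\quad\text{on }\uu+W,
\]
with $a_i(\uu)=\cO(C)$. In the same way, for $\ud\in\Omega-\ug_1$, the function
$P_3$ is concave on $\ud+W$, and there
\[
 P_3(\uq)=\ell+\min_i\big(q_i-d_i-b_i(\ud)\big)
 \quad\text{with }b_i(\ud)=\cO(C).
\]

Let $(l,i,j)$ be a cyclic permutation of $(1,2,3)$ and let $\uu=\ud+\ug_l$. Both
formulas hold on the ball of radius $\ell/10$ about $\uu-\frac\ell2\ue_l$, and only
the indices $i$ and $j$ matter there. Each of $P_1$ and $P_3$ changes gradient along
a plane $q_i-q_j=\text{constant}$ passing within $\cO(C)$ of the center. Between
these two planes, $P_1$ and $P_3$ would have the same gradient, against (S1). So the
planes coincide:
\[
 g_{l,i}-g_{l,j}+a_i(\ud+\ug_l)-a_j(\ud+\ug_l)=b_i(\ud)-b_j(\ud).
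\]
Sum over the three cyclic permutations. The right hand sides cancel. Now average
over $\ud$ in larger and larger parallelograms of $\Omega-\ug_1$. Each bounded
function $a_i$ appears through the difference of two of its translates, so its
contribution tends to $0$. Therefore
\[
 0=\sum_{(l,i,j)}(g_{l,i}-g_{l,j})
  =\log\Big|\frac{(\theta_1+1)\,\theta_2}{(\theta_3+1)\,\theta_1}\Big|
  =3\log\Big(1+\frac1\theta\Big),
\]
a contradiction.
\end{proof}

To prove Theorem~\ref{thm:questions}\,(i), we may assume that $|\det A|=1$. By
Moore's ergodicity theorem \cite{Mo}, for almost every $A$ the lattices
$\diag(e^{-2T},e^T,e^T)A\bZ^3$ with $T\ge0$ are dense among lattices of covolume
$1$. This property is unchanged when $A$ is multiplied on the left by a matrix of
determinant $\pm1$ whose first column is a multiple of $\ue_1$. So, by Fubini's
theorem, it also holds for $A_\uxi$ with almost every $\uxi$.

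For such $A$, suppose that $\|\uL_A-\uP\|\le C-1$ for a $3$-system $\uP$. Take $N$ as
in Proposition~\ref{prop:cubic}. Choose times $T$ along which the lattices converge
to $\bZ[\theta]$, rescaled to covolume $1$, and round them to the nearest integers
$T'$. The $3$-systems $\uP(\uq+(-2T',T',T'))$ are bounded on compact sets, so they
have only finitely many restrictions to each cell. A subsequence converges to a
$3$-system which, up to an additive constant, is within $C$ of $\uL$. This
contradicts Proposition~\ref{prop:cubic}. \qed

\section{Proofs of Theorems \ref{thm:questions}\,(ii) and \ref{thm:H10}}
\label{sec:lacunary}

In case (P) with $\deg t=1$, the map $\uL_\Lambda$ of a lattice
$\Lambda\subset K^3$ with $d(\Lambda)=0$ is a $3$-system. Indeed,
Lemma~\ref{lem:reduced} gives continuity and (S1). Near a point where
$L_{\Lambda,j}<L_{\Lambda,j+1}$, the $j$ shortest vectors of a reduced basis generate
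a fixed submodule. If $\Delta_I$ are its Pl\"ucker coordinates, the sum of the first
$j$ minima is $\max_I(\deg\Delta_I+\sum_{i\in I}q_i)$, which is convex. This gives
(S2).

\begin{lemma}
\label{lem:lacunary}
As $\nu\to\infty$, we have, uniformly for
$\nu!/\sqrt\nu\le\|\uq\|\le\nu!\sqrt{\nu+1}$,
\[
 \uP^\infty_\uxi(\uq)=\nu!\,\uP_\uxi(\uq/\nu!)+o(\|\uq\|).
\]
If $\uxi$ has rational coefficients, then $\uP_\uxi^\infty$ is realizable.
\end{lemma}

\begin{proof}
We use the facts (a) and (b) of section~\ref{sec:tool}. In the series defining
$\xi_i'$, the terms after the $\nu$-th have a bounded effect on the minima at $\uq$,
and the earlier terms have an effect $\cO((\nu-1)!)=o(\|\uq\|)$. The substitution
$t\mapsto t^{\nu!}$ turns a reduced basis at $\uq/\nu!$ into a reduced basis at
$\uq$. This gives the formula.

If the coefficients are rational, put $t_\nu=\lceil e^{\nu!}\rceil$ and consider the
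real numbers $\sum_\nu\xi_i(t_\nu)$. The ranges in the lemma cover all large
$\|\uq\|$, so it suffices to prove the same formula for their minima. As before, only
the $\nu$-th term matters. Fix $C>0$. Finitely many reduced bases of $\Lambda_\uxi$
serve for the ball of radius $C$. Clear their denominators and evaluate them at
$t_\nu$. By Minkowski's second theorem, the minima of $\uxi(t_\nu)$ equal
$\nu!\,\uP_\uxi(\uq/\nu!)+\cO_C(1)$ for $\|\uq\|\le C\nu!$. For $\|\uq\|\ge C\nu!$,
both sides are $\Phi(\uq)+\cO(\nu!)=\Phi(\uq)+\cO(\|\uq\|/C)$ by (b). As $C$ is
arbitrary, the claim follows.
\end{proof}

Given $F$, dilate the points and intervals of $\cT$ by $1/\delta$. Then
Proposition~\ref{prop:key}\,(ii) applies with $\deg t=1$, and part (i) still produces
a zero of $F$, after rescaling the $T_\nu$. Let $c$ be an integer larger than
$\osc(\uq)$ for all points $\uq$ in $\cT$. Let $V(\bF)$ be the set of points $\uxi$
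with $\xi_1,\xi_2\in\bF t^{-1}+\dots+\bF t^{-c}$. We note two implications.
\begin{itemize}
\item[(1)] If $F$ has a zero in $(\bF^\times)^r$, then $\uP_\uxi$ satisfies $\cT$ for
some $\uxi\in V(\bF)$. This is Proposition~\ref{prop:key}\,(ii), followed by reduction
modulo $R$ and a truncation permitted by \eqref{eq:close}.
\item[(2)] If $\uP_\uxi$ satisfies $\cT$ and $\uP_\uxi^\infty$ is realized by $A$, then
$F$ has a zero in $(\bQ^\times)^r$. Indeed, $\uL_A(\nu!\,\uq)/\nu!\to\uP_\uxi(\uq)$ by
Lemma~\ref{lem:lacunary}, so Proposition~\ref{prop:key}\,(i) applies.
\end{itemize}
Taking $F=\{X_1^2-2\}$ and $\bF=\bQ(\sqrt2)$, we obtain a $3$-system which is not
realizable. This proves Theorem~\ref{thm:questions}\,(ii).

For general $F$, let $\uxi\in V(\overline{\bQ})$. By \eqref{eq:reduced} and (S1),
the map $\uP_\uxi$ is determined by the dimensions of the vector spaces
$\{\ux\in\Lambda_\uxi\,;\,\ux\preceq\uv\}$ with $\uv\in\bZ^3$. Since
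$t^cR^3\subseteq\Lambda_\uxi\subseteq t^{-c}R^3$, those with $\|\uv\|\le c+1$
determine all the others. Each is the corank of an explicit matrix whose entries are
polynomials in the $2c$ coefficients of $\uxi$. By elimination theory, we can thus
compute finitely many points of $V(\overline{\bQ})$ which give all the possible maps
$\uP_\uxi$. Keep those for which $\uP_\uxi$ satisfies $\cT$.

By Lemma~\ref{lem:lacunary}, the realizability of $\uP_\uxi^\infty$ depends only on
$\uP_\uxi$, and it holds for $\uxi\in V(\bQ)$. So, by (1) and (2), $F$ has a zero in
$(\bQ^\times)^r$ if and only if $\uP_\uxi^\infty$ is realizable for one of the points
kept. As each rational number is a difference of two non-zero ones,
Theorem~\ref{thm:H10} follows. \qed

\section{Constraints on the spectra}
\label{sec:appl}

We end with the proof of Corollary~\ref{cor:main}. For $m\in\bZ$, define polynomials
$X_m,Y_m\in\bZ[t]$ by $X_m+Y_m\sqrt{t^2-1}=(t+\sqrt{t^2-1})^m$. Then $X_m$ has degree
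$|m|$ and $Y_m(1)=m$. The next lemma is the analogue of a result of Denef \cite{De} for
polynomial rings.

\begin{lemma}
\label{lem:pell}
In case {\rm(Z)}, let $t,X,Y\in R$ satisfy $\deg t>0$ and $X^2-(t^2-1)Y^2=1$. Then
$(X,Y)=\pm(X_m(t),Y_m(t))$ for some $m\in\bZ$.
\end{lemma}

\begin{proof}
Choose a square root $\rho\in K$ of $t^2-1$ with $\deg(t+\rho)=\deg t$. Multiplying
$X+Y\rho$ by a power of $t+\rho$ gives another solution in $R$. So we may assume that
$|\deg(X+Y\rho)|\le\frac12\deg t$. The inverse $X-Y\rho$ satisfies the same bound.
Thus $\deg(2Y\rho)\le\frac12\deg t$, so $Y=0$ and $X=\pm1$.
\end{proof}

(i) Let $f\in\bZ[Z_1,\dots,Z_e]$. Consider the system
\[
 f(Z)=0,\qquad U_i^2-(t^2-1)V_i^2=1,\qquad V_i=Z_i+(t-1)W_i\quad(1\le i\le e)
\]
in the unknowns $t,U_i,V_i,W_i,Z_i$. Suppose that it has a solution in $R$ with
$\deg t>0$ and $\deg Z_i=0$ for all $i$. By Lemma~\ref{lem:pell}, each $Z_i$ is
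congruent to an integer modulo $t-1$. Comparing degrees, it is equal to that integer.
So $f$ has a zero in $\bZ^e$. Conversely, an integer zero with all $|Z_i|\ge2$ gives
such a solution, with non-zero coordinates.

Now take $f$ of the form $f_0(Z'-Z'')$, so that any integer zero can be translated to
one with large coordinates. Apply Theorem~\ref{thm:main} to the above system, and
shrink $\cB$ by requiring the components of $\pi$ attached to the $Z_i$ to vanish. The
component attached to $t$ is then at most $0$ on $\cS(Q)\cap\cB$ if and only if $f_0$
has no integer zero. By Matiyasevich's theorem \cite{Mat}, no algorithm decides this.

(ii) Take $F=\{X_1^3-X_2^2-X_3\}$. A zero with denominator $d$ gives the integer zero
$(d^2X_1,d^3X_2,d^6X_3)$. So a point $\theta\in G(F)$ with $\theta_1>2\theta_3$ yields
integers violating Hall's conjecture. Conversely, if the conjecture fails, there are
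$\varepsilon>0$ and solutions of $0<|x^3-y^2|\le|x|^{1/2-\varepsilon}$ with
$|x|\to\infty$, and a subsequence gives such a point. Thus the conjecture says that
$\pi_1-2\pi_3\le0$ on $\cS(Q)\cap\cB$.

(iii) Take $F=\{X^2-(t^2-1)Y^2-1\}$. By Lemma~\ref{lem:pell}, on the part of $G(F)$
where $\deg X=1$, the positive values of $\deg t$ are exactly the numbers $1/m$ with
$m\ge1$, and the corresponding points lie in $[0,1]^3$. These numbers do not form a
semi-algebraic set. By Theorem~\ref{thm:main} and the Tarski--Seidenberg theorem,
$\cS(Q)$ is not semi-algebraic. \qed

\end{document}
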